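\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{Rema}{Remark}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}

\title[Helicoidal Euler equations]
{Global well-posedness and blow-up for the helicoidal Euler equations}
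\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional incompressible Euler equations with helicoidal symmetry. Without swirl, we prove global well-posedness in the critical space $B^1_{\infty,1}$, with no weight and no decay; for finite energy the vorticity grows at most like $t^{4/3}$. With swirl, global regularity is false: we construct smooth helicoidal data, supported in a cylinder and with arbitrarily small swirl, whose solutions blow up in finite time.
\end{abstract}

\maketitle

{\bf AMS Subject Classifications}: 35Q31 (35B44 76B03)

{\bf Keywords}: Helicoidal Euler equation; Critical spaces; Global existence; Blow-up.

\section{Introduction}

We consider the Euler system for an ideal incompressible fluid,
$$
{\rm(E)}\qquad
\partial_tu+(u\cdot\nabla)u+\nabla\Pi=0,\qquad \dv u=0,\qquad u_{|t=0}=u^0,
$$
where $u$ is the velocity on $\RR^3$ and $\Pi$ the pressure. We write $\omega=\curl u$.

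The system is locally well-posed in Sobolev spaces \cite{K} and in the critical Besov space $B^1_{\infty,1}$ \cite{PP}. A smooth solution persists as long as $\|\omega\|_{L^\infty}$ is integrable in time \cite{BKM}. At critical regularity, global existence was obtained by Vishik \cite{V} in the plane, and by Abidi, Hmidi and Keraani \cite{AHK} for axisymmetric flows without swirl. For the latter flows, Lim and Jeong \cite{LJ} bounded the growth of the vorticity by $t^{4/3}$.

In the opposite direction, the layer cascades of C\'ordoba and Mart\'inez-Zoroa \cite{CM} have led to blow-up from smooth data without forcing, on $\RR^3$ by OpenAI \cite{O} (see the exposition \cite{Z}) and on the torus by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. The Boussinesq system was treated by X.~Chen, H.~Hou and H.~Xiang \cite{CHX}, and axisymmetric flows with swirl by Shao, Wei and Zhang \cite{SWZ} and by Bang, Cheskidov and H.~Hou \cite{BCH}.

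This paper concerns the other classical symmetry. Put
$$
Jx=e_3\times x,\qquad S_\theta x=e^{\theta J}x+\theta e_3,\qquad h(x)=Jx+e_3,\qquad r=|Jx|.
$$
\begin{definition}
A vector field $u$ is helicoidal if $u(S_\theta x)=e^{\theta J}u(x)$ for all $\theta$ and $x$. Its swirl is the function $u\cdot h$.
\end{definition}
Such a field is defined on $\cD=\RR^2\times(\RR/2\pi\ZZ)$. Any other nonzero pitch reduces to this one by a dilation and a reflection.

Without swirl, global solutions were obtained in a pipe by Dutrifoy \cite{D} and Ettinger and Titi \cite{ET}. In the whole space they were obtained, under decay assumptions on the vorticity, by Danchin \cite{Da}, Bronzi, Lopes Filho and Nussenzveig Lopes \cite{BLL}, and Guo and Zhao \cite{GZ}. Critical regularity was reached by Abidi and Sakrani \cite{AS}, who include the absence of swirl in the word ``helicoidal''. They assume
\begin{equation}\label{AS}
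(1,x_1,x_2)u^0\in L^2(\cD),\quad \omega^0\in\dot{\mathscr B}^0_{2,1},\quad (1,x_1,x_2)\omega^0\in\dot{\mathscr B}^0_{\infty,1},\quad \omega^0_3\in\dot{\mathscr B}^0_{1,1},
\end{equation}
where the norm of $\dot{\mathscr B}^0_{p,1}$ is the sum of the $\dot B^0_{p,1}(\RR^2)$ norms of the vertical Fourier coefficients. Their bound is a triple exponential in time. For nonzero swirl, global well-posedness is recorded as open in the recent paper \cite{DLN}.

Our first result removes all the weights and all the integrability from \eqref{AS}.

\begin{theorem}\label{T1}
Let $u^0\in B^1_{\infty,1}(\RR^3)$ be divergence free, helicoidal and without swirl. Then {\rm(E)} has a unique global solution $u\in C(\RR_+;B^1_{\infty,1})$. It is helicoidal and without swirl, and
$$
\|u(t)\|_{L^\infty}+\|\omega(t)\|_{L^\infty}\le C_0e^{C_0t},\qquad
\|u(t)\|_{B^1_{\infty,1}}\le \exp(C_0e^{C_0t}).
$$
If in addition $u^0\in L^2(\cD)$, then
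$$
\|u(t)\|_{L^\infty}\le C_0(1+t)^{\frac13},\quad
\|\omega(t)\|_{L^\infty}\le C_0(1+t)^{\frac43},\quad
\|u(t)\|_{B^1_{\infty,1}}\le e^{C_0(1+t)^{7/3}}.
$$
The constant $C_0$ depends only on the norms of $u^0$.
\end{theorem}

Our main result is that the one remaining hypothesis, the absence of swirl, cannot be removed, however smooth and localized the data are.

\begin{theorem}\label{T2}
For every $\delta\in(0,1)$ there is a divergence free helicoidal field $u^0\in C^\infty(\RR^3)$, vanishing for $r\ge3$, with
$$
\|u^0\|_{L^\infty}\ge1,\qquad\|u^0\cdot h\|_{L^\infty}\le\delta,
$$
whose smooth solution has a finite lifespan $T^*\le\delta$. In particular
$\int_0^{T^*}\|\omega(t)\|_{L^\infty}dt=\infty$.
\end{theorem}

\begin{Rema}
Data satisfying \eqref{AS} belong to $B^1_{\infty,1}\cap L^2(\cD)$, because a horizontal dyadic block of one vertical mode meets a bounded number of three-dimensional blocks. The data of Theorem \ref{T2} satisfy \eqref{AS}. We do not claim that the rates in Theorem \ref{T1} are optimal.
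\end{Rema}

\noindent{\bf Scheme of the proof and organization of the paper.}
Theorem \ref{T1} follows from an explicit formula for the vorticity, to which we apply the decomposition method of \cite{V,HK}. The exponent $4/3$ comes from the conservation of energy, as in \cite{LJ}.

For Theorem \ref{T2} we add waves, one at a time, to exact solutions. The analytic framework is that of \cite{O}: Gevrey expansions, a one-sided bound on the pressure Hessian maintained by a one-sided wave profile, and a coercive two-point problem for the mean flow that also localizes the initial velocity. We perturb the flow map, as in \cite{SWZ}, and use the Fej\'er profile, as in \cite{BCH}. From \cite{CHX} (see the account in \cite{BCH}) come the comparison argument for the early history of a wave and the idea of releasing a wave when the shear of its predecessor returns to zero.

Two ingredients are added. First, helicoidal waves obey a scalar equation of Boussinesq type, in which the turning of $h$ along a trajectory acts as gravity. Second, we tune the amplitude of each wave so that the shear of the next one returns to zero almost tangentially. This gives an amplification factor that is exponential in a power of the previous frequency, so crude polynomial estimates suffice everywhere else.

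Section 2 contains the functional tools and Section 3 the geometric identities. The theorems are proved in Sections 4 and 5. Two lemmas are placed in the Appendix.

\medskip
\noindent{\bf Notations.} The letter $C$ denotes absolute constants, also when it is an exponent, and $a\lesssim b$ means $a\le Cb$. A dot is a time derivative. We write $\Phi(t,a)$ for the flow of $u$, $F=\nabla\Phi$ with $F_{ij}=\partial_j\Phi_i$, and $H=(\nabla^2\Pi)\circ\Phi$. The Leray projector and the scalar product of $L^2(\cD)$ are $\PP$ and $\langle\cdot,\cdot\rangle$.

\section{The functional tool box}

Let $(\Delta_q)_{q\ge-1}$ be the Littlewood--Paley blocks and $\|f\|_{B^s_{\infty,1}}=\sum_q2^{qs}\|\Delta_qf\|_{L^\infty}$. For divergence free $u$,
\begin{equation}\label{lip}
\|\nabla u\|_{L^\infty}\lesssim\|u\|_{B^1_{\infty,1}}\lesssim\|u\|_{L^\infty}+\|\omega\|_{B^0_{\infty,1}}.
\end{equation}
The pressure is always normalized by $\nabla\Pi=\nabla(-\Delta)^{-1}\dv\dv(u\otimes u)$. We use the following local theory.

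\begin{proposition}\label{local}
Let $u^0$ be divergence free.

{\rm(i)} \cite{PP} If $u^0\in B^1_{\infty,1}(\RR^3)$, there is a unique solution in $C([0,T];B^1_{\infty,1})$, with $T>0$ depending only on $\|u^0\|_{B^1_{\infty,1}}$.

{\rm(ii)} \cite{K,BKM} If $u^0\in H^\infty(\cD)$, there is a unique maximal solution in $C([0,T^*);H^\infty)$, and $\int_0^{T^*}\|\omega\|_{L^\infty}dt=\infty$ if $T^*<\infty$. If $T<T^*$ and data converge to $u^0$ in $H^\infty$, their solutions eventually exist on $[0,T]$ and converge in $C([0,T];H^\infty)$.
\end{proposition}

The standard proofs of (ii) apply to $\cD$ as to $\RR^3$. The iterative scheme behind (i) also propagates the $L^2(\cD)$ norm, so periodic solutions with $u^0\in L^2(\cD)$ conserve their energy. By uniqueness, helicoidal data give helicoidal solutions.

For a normed function space $X$ we use the Gevrey norms
$$
\|f\|_{X,\rho}=\sum_{j\ge0}\frac{\rho^j}{j!^2}\max_{|\alpha|=j}\|\partial^\alpha f\|_X .
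$$
The derivatives act on $a\in\cD$ and, when it is present, on an angle $\vt\in\RR/2\pi\ZZ$. They never act on $t$. We write $\|f\|_\rho$ if $X=L^2(\cD)$, and $|f|_\rho$ if $X$ is $L^\infty$ in all the variables.

\begin{lemma}\label{gev}
Let $0<\rho'<\rho\le1$ and $X=L^2$ or $L^\infty$.

{\rm(i)} $\|fg\|_{X,\rho}\le|f|_\rho\|g\|_{X,\rho}$. The series that defines $\|\cdot\|_{X,\rho'}$, formed with the commutators $[\partial^\alpha,f]g$, is at most $(\rho'/\rho)|f|_\rho\|g\|_{X,\rho'}$.

{\rm(ii)} $\|\partial f\|_{X,\rho'}\lesssim(\rho-\rho')^{-2}\|f\|_{X,\rho}$.

{\rm(iii)} On $\cD$, $\|f\|_{L^\infty}\lesssim\rho^{-2}\|f\|_\rho$ and $\|fg\|_\rho\lesssim\rho^{-2}\|f\|_\rho\|g\|_\rho$.

{\rm(iv)} Let $0<\eps\le1$ and $U^\eps(a)=U(a,\phi(a)/\eps)$, where $|\partial^\alpha\phi|\le C$ on the support of $U$ for all $\alpha$. Then $|U^\eps|_{\eps\rho/C}\lesssim|U|_\rho$.

Parts {\rm(i)} and {\rm(iii)} also hold for the series truncated at any order $\ge4$.
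\end{lemma}

\begin{proof}
Part (i) is the Leibniz formula, and (ii) follows from $(j+1)^2\theta^j\lesssim(1-\theta)^{-2}$. For (iii), estimate the factor that carries $i\le j/2$ derivatives by $H^2\subset L^\infty$. The loss $\rho^{-2}(i+2)^4$ comes with the gain $\binom ji^{-1}\le2^{-i}$. For (iv), use the Fa\`a di Bruno formula and the fact that a set of $j$ elements has at most $2^jj!/i!$ partitions into $i$ blocks.
\end{proof}

We shall often use the following \emph{absorption argument}. Suppose that a linear problem satisfies an a priori estimate with constant $P^C$, where $P\ge2$, and that its coefficients are bounded by $P^C$ in $|\cdot|_{\rho_1}$. Apply the estimate to every $\partial^\alpha$ of a smooth solution and sum up to a finite order. By (i), the commutators are absorbed as soon as $\rho\le P^{-C}\rho_1$. The estimate therefore holds in the Gevrey norms of all such radii $\rho$, truncated or not.

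\section{Geometric properties of helicoidal flows}

For a helicoidal solution, $\Phi(t,S_\theta a)=S_\theta\Phi(t,a)$. Differentiation in $\theta$ gives
\begin{equation}\label{Fh}
F(t,a)h(a)=h(\Phi(t,a)).
\end{equation}

\subsection{The vorticity in the absence of swirl}
We denote by $\underline f$ the average of $f$ in $x_3$.

\begin{proposition}\label{cauchy}
Let $u\in C([0,T];B^1_{\infty,1})$ be a helicoidal solution with $u^0\cdot h=0$. Then $u\cdot h=0$, $\omega=\omega_3h$, and
\begin{equation}\label{vort}
\omega(t,\Phi(t,a))=\omega^0(a)+\omega^0_3(a)\,J(\Phi(t,a)-a).
\end{equation}
\end{proposition}

\begin{proof}
A helicoidal field $v$ satisfies $(h\cdot\nabla)v=Jv$, hence $\nabla(v\cdot h)=h\times\curl v$. For $v=\nabla\Pi$ this shows that $h\cdot\nabla\Pi$ is constant in space. The constant is zero, since $h=e_3$ on the axis and $\underline{\partial_3\Pi}=0$. Thus $(\partial_t+u\cdot\nabla)(u\cdot h)=u\cdot Ju=0$. So $u\cdot h=0$ and $h\times\omega=0$. Finally, the Cauchy formula and \eqref{Fh} give $\omega\circ\Phi=F\omega^0=\omega^0_3\,h(\Phi)$.
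\end{proof}

\begin{lemma}\label{BS}
Let $u\in B^1_{\infty,1}$ be divergence free, helicoidal and without swirl. Then $\|Ju\|_{L^\infty}+\|u-\underline u\|_{L^\infty}\lesssim\|\omega\|_{L^\infty}$, and for $0<\lambda\le1$,
\begin{equation}\label{loc}
|u(x)|\lesssim\lambda\|\omega\|_{L^\infty(B(x,\lambda))}+\lambda^{-1}|h(x)|^{-\frac12}\|u\|_{L^2(\cD)}.
\end{equation}
\end{lemma}

\begin{proof}
The spectrum of $u-\underline u$ lies outside the unit ball, so $\|u-\underline u\|_{L^\infty}\lesssim\sum_q2^{-q}\|\omega\|_{L^\infty}$. The field $\underline u$ is invariant under rotations, bounded and divergence free, so it has no radial component. Its angular component is $r^{-1}\int_0^r\underline{\omega_3}(r')r'dr'$, which is bounded by $\|\omega\|_{L^\infty}$ because $r|\omega_3|\le|\omega|$.

The interior estimate for the div-curl system gives
$$
|u(x)|\lesssim\lambda\|\omega\|_{L^\infty(B(x,\lambda))}+\lambda^{-3/2}\|u\|_{L^2(B(x,\lambda))}.
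$$
At least $|h(x)|/(C\lambda)$ of the balls $S_\theta B(x,\lambda)$ are pairwise disjoint in $\cD$, and they all carry the same energy. This proves \eqref{loc}.
\end{proof}

\subsection{Waves in the presence of swirl}
In this subsection $u\in C([0,T];H^\infty(\cD))$ is any helicoidal solution and $T\le1$. We have $\ddot F+HF=0$ and $\det F=1$. For matrices $G,G'$ and a vector field $\psi$, set
$$
\cC_G\psi=\big(G^T\nabla\psi-(\nabla\psi)^TG,\ \cof G:\nabla\psi\big),\qquad
\mathcal B(G,G')=\partial_\sigma^2\det(G+\sigma G')_{|\sigma=0}.
$$
The div-curl identity for $\psi\circ\Phi^{-1}$ gives
\begin{equation}\label{dc}
\|\nabla\psi\|_{L^2}\lesssim\|F\|_{L^\infty}^C\|\cC_F\psi\|_{L^2}.
\end{equation}
For any map $\Phi$, the components of $\cC_F\ddot\Phi+(0,\mathcal B(F,\dot F))$ are those of $\curl(F^T\ddot\Phi)$ and $\partial_t^2\det F$. For a solution of (E), therefore,
\begin{equation}\label{lag}
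\cC_F\ddot\Phi+(0,\mathcal B(F,\dot F))=0.
\end{equation}

We now follow the particle $a_*=e_1$ and evaluate everything at this label. Put $h_*=h(a_*)$ and
$$
h(t)=F(t)h_*,\qquad n=h/|h|,\qquad g=2\dot n/|h|.
$$
Note that $|h|\ge1$ by \eqref{Fh}. A \emph{Jacobi field} is a function $Y(t)=F(t)e$ with $e$ not parallel to $h_*$. Write its projection on $h^\perp$ as $ym$, with $y>0$ and $|m|=1$, and let $l=\pm n\times m$. Define
$$
c=h\cdot\dot Y-\dot h\cdot Y,\quad\Gamma=g\cdot Y,\quad\varpi=\dot m\cdot l,\quad V=\varpi^2-Hm\cdot m-3(\dot n\cdot m)^2 .
$$
The number $c$ is the derivative of the swirl in the direction $Y$.

\begin{lemma}\label{ode}
Let $Z=zm+\zeta h$ and $\mu=h\cdot\dot Z-\dot h\cdot Z$. Then
\begin{equation}\label{id}
\begin{gathered}
|h|^2\dot\zeta=\mu+2z\,\dot h\cdot m,\qquad h\cdot(\ddot Z+HZ)=\dot\mu,\\
m\cdot(\ddot Z+HZ)=\ddot z-Vz+\mu\,g\cdot m .
\end{gathered}
\end{equation}
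In particular $c$ is constant. With $s=z/y$, the equation $\ddot z=Vz$ is equivalent to
\begin{equation}\label{seq}
\partial_t(y^2\dot s)=c\,\Gamma s .
\end{equation}
If this equation holds and $\mu=0$, then
\begin{equation}\label{N}
\ddot Z+HZ=Nl,\qquad N=2\varpi y\dot s-cs\,g\cdot l .
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from $h\cdot\dot m=-\dot h\cdot m$, and the second from $\ddot h+Hh=0$. Next,
$$
\ddot Z+HZ=\ddot zm+2\dot z\dot m+z(\ddot m+Hm)+\ddot\zeta h+2\dot\zeta\dot h .
$$
Multiply by $m$, insert the value of $\dot\zeta$, and use $m\cdot\ddot m=-\varpi^2-(\dot n\cdot m)^2$. This gives the third identity. Multiplication by $l$ gives
$$
l\cdot(\ddot Z+HZ)=2\varpi\dot z+V_1z+\mu\,g\cdot l,
$$
where $V_1(t)$ does not depend on $Z$. For $Z=Y$ these formulas read $\ddot y=Vy-c\,g\cdot m$ and $2\varpi\dot y+V_1y+c\,g\cdot l=0$. Eliminating $V$ and $V_1$ yields \eqref{seq} and \eqref{N}.
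\end{proof}

\begin{definition}
A wave on $[0,T]$ is a pair $(Y,z)$, where $Y$ is a Jacobi field and $z$ is a positive solution of $\ddot z=Vz$ with $z(T)=1$ and $z(t')\le2z(t)$ for $t'\le t$.
\end{definition}

Waves exist if $V\ge-T^{-2}$. Indeed, take $\dot z(0)=2z(0)/T>0$. The function $\dot z/z$ solves a Riccati equation, and comparison gives
\begin{equation}\label{ric}
0<T^{-1}\tan(\arctan2-t/T)\le\dot z/z\le\max\big(2/T,\|V\|_{L^\infty}^{1/2}\big).
\end{equation}

Given a wave, let $k_*=\pm l(0)$ and $k=F^{-T}k_*$, so that $k$ is parallel to $l$. Set $\|Z\|_{(i)}=\sum_{j\le i}\sup_t|\partial_t^jZ|/z$.

\begin{lemma}\label{lin}
Let $P\ge2$. Suppose that $|F|+|\dot F|+|\ddot F|\le P^C$ at $a_*$ and $|\dot z|\le Pz$. Then all functions $Z\in C^2$ and $q\in C^0$ with $Z(0)=0$ satisfy
\begin{equation}\label{est}
\|Z\|_{(2)}+\|q\|_{(0)}\le P^C\Big(\|\ddot Z+HZ+qk\|_{(0)}+\|k\cdot Z\|_{(2)}+\frac{|k(0)\times\dot Z(0)|}{z(0)}\Big).
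\end{equation}
\end{lemma}

\begin{proof}
Call $E$ the expression in parentheses. After subtracting $(k\cdot Z)k/|k|^2$, we may assume that $Z=wm+\zeta h$. We have $|\dot Z(0)|\le P^CEz(0)$ and $\int_0^tz\le2z(t)$. So \eqref{id} gives $|\mu|+|\ddot w-Vw|\le P^CEz$. Integrating
$$
\partial_t\big(z^2\partial_t(w/z)\big)=z(\ddot w-Vw),
$$
we find $|\partial_t(w/z)|\le P^CE$. This bounds $w$ and its two derivatives by $P^CEz$. The bounds for $\zeta$ follow from \eqref{id}, and then the bound for $q$ is immediate.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Some a priori estimates}
Let $u$ be the maximal solution given by Proposition \ref{local}(i), and put
$$
d(t)=1+\int_0^t\|Ju\|_{L^\infty}dt',\qquad U(t)=\int_0^t\|\nabla u\|_{L^\infty}dt'.
$$
By \eqref{vort}, $\|\omega(t)\|_{L^\infty}\le d(t)\|\omega^0\|_{L^\infty}$.

\begin{proposition}\label{apriori}
We have $d(t)+\|u(t)\|_{L^\infty}\le C_0e^{C_0t}$. If $u^0\in L^2(\cD)$, then $d(t)\le C_0(1+t)^{4/3}$ and $\|u(t)\|_{L^\infty}\le C_0(1+t)^{1/3}$.
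\end{proposition}

\begin{proof}
Lemma \ref{BS} gives $\dot d\le C_0d$ and controls every part of $u$ except $\underline{u_3}$. That part satisfies $\partial_t\underline{u_3}=\underline{u_1\omega_2-u_2\omega_1}$, whose right side is at most $C_0d^2$.

Now let the energy be finite. Since $\omega_3$ is transported, $|\omega|\le C_0M$ on $B(x,1)$, where $M=\min(|h(x)|,d(t))\ge1$. Taking $\lambda=M^{-3/4}$ in \eqref{loc} gives $|u(t,x)|\le C_0M^{1/4}\le C_0d^{1/4}$. Hence $\dot d\le C_0d^{1/4}$.
\end{proof}

\begin{proposition}\label{logest}
We have $\|\omega(t)\|_{B^0_{\infty,1}}\lesssim d(t)(1+U(t))\|\omega^0\|_{B^0_{\infty,1}}$.
\end{proposition}

\begin{proof}
Write \eqref{vort} as $\omega\circ\Phi=G\omega^0$. The matrix $G$ satisfies $|G|\le d$ and $|\nabla G|\lesssim e^U$. Define $\omega_q$ by $\omega_q\circ\Phi=G\Delta_q\omega^0$, and let $b_q=\|\Delta_q\omega^0\|_{L^\infty}$. Then
$$
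\omega=\sum_q\omega_q,\qquad\|\omega_q\|_{L^\infty}\le d\,b_q,\qquad\|\nabla\omega_q\|_{L^\infty}\lesssim2^qe^{2U}d\,b_q .
$$
For $j<q$, write $\Delta_q\omega^0=\dv\Omega_q$ with $\|\Omega_q\|_{L^\infty}\lesssim2^{-q}b_q$. If $\varphi_j$ is the kernel of $\Delta_j$, then
$$
\Delta_j\omega_q(x)=\int\varphi_j(x-\Phi(t,a))\,G(t,a)\dv\Omega_q(a)\,da ,
$$
and an integration by parts bounds this by $C2^{j-q}e^Ud\,b_q$. With the Bernstein inequality for $j>q$, we obtain
$$
\|\Delta_j\omega_q\|_{L^\infty}\lesssim d\,b_q\min(1,e^{2U}2^{-|j-q|}).
$$
It remains to sum over $j$ and $q$.
\end{proof}

\subsection{Existence and uniqueness}
By \eqref{lip} and Proposition \ref{logest},
$$
\dot U\lesssim\|u\|_{B^1_{\infty,1}}\le C\|u\|_{L^\infty}+C_0d\,(1+U).
$$
Gronwall's lemma and Proposition \ref{apriori} give the stated bounds on the maximal interval. By Proposition \ref{local}(i), the solution is global and unique. \qed

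\section{Proof of Theorem \ref{T2}}

Fix a function $\chi_1(r)$ of Gevrey class $2$, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. The operator
$$
\cA=\curl\,\chi_1(1-\Delta)^{-1}\chi_1\curl
$$
is bounded and nonnegative on $L^2(\cD)$ and commutes with screw motions. Its values are divergence free and supported in $\{r\le3\}$.

\begin{definition}
Let $L,K\ge1$. A helicoidal solution $u\in C([0,T];H^\infty(\cD))$, with $u(0)$ supported in $\{r\le3\}$, is $(L,K)$-admissible if:

{\rm(A1)} $\|\partial_t^j(F-{\rm Id})(t)\|_{1/L}\le L$ for $j=0,1,2$ and $t\in[0,T]$;

{\rm(A2)} $H\le K^2{\rm Id}$ on $[0,T]\times\cD$, and $|\dot n|\le K$ at $a_*$;

{\rm(A3)} $-\langle\nabla u(0)v,v\rangle\le K\|v\|_{L^2}^2+L\langle\cA v,v\rangle$ for all divergence free $v\in L^2$.
\end{definition}
Admissibility is preserved when $L$ or $K$ increases. By (A2), $V\ge-4K^2$ for every Jacobi field.

\subsection{Adding a wave to an exact solution}

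\begin{proposition}\label{add}
There is an absolute constant $C_1$ such that the following holds for all large $P$. Let $u$ be $(P,K)$-admissible on $[0,T]$, with $1/P\le T\le1/(4K)$, and let $(Y,z)$ be a wave with $|\dot z|\le Pz$. Let $b\perp k_*$ satisfy $|b|\le Pz(0)$, and let $(\cZ,q_*)$ solve, at the label $a_*$,
\begin{equation}\label{kelvin}
\ddot\cZ+H\cZ+q_*k=0,\qquad k\cdot\cZ=0,\qquad\cZ(0)=0,\qquad\dot\cZ(0)=b .
\end{equation}
Then for $0<\eps\le P^{-C_1}$ there is a solution $u^+\in C([0,T];H^\infty)$, depending continuously on $b$, such that:

{\rm(i)} $u^+$ is $(\eps^{-2},K^+)$-admissible, with $K^+=K+\sup_t(q_*|k|^2)_++2/P$;

{\rm(ii)} at $a_*$, $F^+=F+\cZ\otimes k_*+O(\eps^{1/3})$ in $C^2([0,T])$;

{\rm(iii)} $\|u^+(0)-u(0)\|_{L^\infty}\le\eps^{1/2}$ and, for every $j$,
$$
\|u^+(0)-u(0)\|_{H^j}\le C(j)\big(z(0)\eps^{-2j}+\eps P^{C_1j}\big).
$$
\end{proposition}

\begin{proof}
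The constant $C_1$ is chosen last, so that any expression $\eps^\gamma P^C$ below, with $\gamma>0$, is small.

\subsubsection*{Step 1: The leading profile}
The map $X(a)=e^{-a_3J}(a_1,a_2,0)-a_*$ is invariant under screw motions. Put
$$
\phi=k_*\cdot X,\qquad k_0=\nabla\phi,\qquad k=F^{-T}k_0 .
$$
Since $k_0\cdot h=0$, we have $k_0(a_*)=k_*$. By (A1) and Lemma \ref{gev}, the matrices $F$ and $F^{-1}=\cof F^T$, their first two time derivatives, and $H$ are bounded by $P^C$ in $|\cdot|_{1/(4P)}$.

By symmetry, \eqref{est} holds on the helix $\{X=0\}$. By perturbation it holds, with the same weight $z(t)$, at every label of a tube $\{|X|\le P^{-C}\}$. By absorption it holds in the Gevrey norms on this tube, for radii at most $P^{-C}$.

Let $b(a)$ be the projection of $e^{a_3J}b$ on $k_0(a)^\perp$, and solve \eqref{kelvin} at each label of the tube. The solution, still denoted by $(\cZ,q_*)$, has Gevrey norms at most $P^C$ relative to the weight $z$. Next choose $\ell=P^{-C}$ so small that, in $\cO=\{|X|\le\ell\}$, the function $q_*|k|^2$ differs from its value at $a_*$ by at most $1/P$, and so that $\ell^{4/3}\le P^{-3}$. Let $0\le\chi\le1$ be a fixed Gevrey-$2$ cutoff in the variable $X/\ell$, supported in $\cO$, with $\chi(a_*)=1$.

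Let $\mathcal F_M(\vt)=M^{-1}|\sum_{j=1}^Me^{ij\vt}|^2$ be the Fej\'er kernel, and let $f$ be the function of mean zero with $f'=(\mathcal F_M-1)/(M-1)$. Then $f'(0)=1$ and $-1/(M-1)\le f'\le1$. For a suitable integer $M\le P^C$ we therefore have
\begin{equation}\label{onesided}
\chi f'q_*|k|^2\le\sup_t\big(q_*|k|^2\big)_+(t,a_*)+1/P .
\end{equation}
Set $Z^0=\chi f\cZ$ and $q^0=\chi fq_*$.

\subsubsection*{Step 2: The two-scale equations}
A \emph{profile} is a function $U=\bar U(t,a)+\tilde U(t,a,\vt)$, where $\tilde U$ has mean zero in $\vt$ and is supported in $\cO$. We look for an approximate flow
$$
\Phi_*=\Phi+\eps Z^\eps,\qquad Z^\eps(t,a)=Z(t,a,\phi(a)/\eps),
$$
with a helicoidal profile $Z$. The components of $D=k_0\partial_\vt+\eps\nabla$ commute, and $F_*=\nabla\Phi_*=(F+DZ)^\eps$.

The field $F^T\ddot\Phi$ is a gradient, and $(DZ)^T\ddot\Phi=D(Z\cdot\ddot\Phi)+\eps F^THZ$. Introduce an unknown $q=\tilde q$ and put
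$$
\Psi=\partial_\vt^{-1}\big(q-(\partial_\vt Z\cdot\ddot Z)^\sim\big),\qquad\cN=(\nabla Z)^T\ddot Z+\nabla\Psi,
$$
where $\partial_\vt^{-1}$ is the primitive of mean zero. After adding $D\Psi$, we see that $\eps^{-1}F_*^T\ddot\Phi_*$ equals, up to a gradient, the value at $\vt=\phi/\eps$ of
\begin{equation}\label{mom}
F^T(\ddot Z+HZ)+qk_0+\overline{\partial_\vt Z\cdot\ddot Z}\,k_0+\eps\cN .
\end{equation}
The Piola identity gives
$$
\det(F+DZ)-1=D\cdot\cM,\qquad\cM=\int_0^1\cof(F+\sigma DZ)^TZ\,d\sigma .
$$
Since $\partial_\vt Z\otimes k_0$ has rank one, $\cM=F^{-1}Z+\cQ+\eps\cM_1$, where
$$
\cQ=\tfrac12F^{-1}\big((k\cdot\partial_\vt Z)Z-(k\cdot Z)\partial_\vt Z\big),\qquad k_0\cdot\cQ=0 .
$$
Here $\cM_1$ is a polynomial in $\eps,F,k_0,Z,\partial_\vt Z,\nabla Z$. It is at least quadratic in $Z$ and its derivatives, and $k_0$ occurs in it only together with $\partial_\vt Z$. We are thus led to the system
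\begin{gather}
\partial_t^2\tilde Z+H\tilde Z+qk=-\eps F^{-T}\tilde\cN,\qquad
k\cdot\tilde Z=-\eps\big(k_0\cdot\tilde\cM_1+\partial_\vt^{-1}\dv\tilde\cM\big),\label{osc}\\
\begin{gathered}
\PP F^T(\partial_t^2+H)\bar Z=-\PP\big(\overline{\partial_\vt Z\cdot\ddot Z}\,k_0+\eps\bar\cN\big),\\
\dv F^{-1}\bar Z=-\dv(\bar\cQ+\eps\bar\cM_1).
\end{gathered}\label{mean}
\end{gather}
The only terms on the right without a factor $\eps$ are $\overline{\partial_\vt Z\cdot\ddot Z}$ and $\bar\cQ$. Both depend on $\tilde Z$ alone. Both vanish for $\tilde Z=Z^0$, because $\overline{ff'}=0$ and $k\cdot\cZ=0$.

For the oscillating part of the initial velocity we take
$$
B=D\times\Big(\chi\,\partial_\vt^{-1}f\ \frac{b\times k_0}{|k_0|^2}\Big)=\chi fb+\eps w,\qquad D\cdot B=0 .
$$

\subsubsection*{Step 3: Iteration}
Start from $(Z^0+\eps tw,q^0)$. Given $(Z,q)$ with $Z(0)=0$ and $\partial_t\tilde Z(0)=B$, insert it in the right sides of \eqref{osc} and \eqref{mean}, and define the next iterate $(Z^\flat,q^\flat)$ as follows.

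At each $(a,\vt)$, \eqref{osc} is a linear differential equation with a constraint. We solve it with $\tilde Z^\flat(0)=0$ and $k_0\times(\partial_t\tilde Z^\flat(0)-B)=0$. Differentiating the constraint at $t=0$ gives
$$
k_0\cdot\partial_t\tilde Z^\flat(0)=-\eps\partial_\vt^{-1}\dv B=k_0\cdot B,
$$
so that $\partial_t\tilde Z^\flat(0)=B$.

We solve \eqref{mean} by $\bar Z^\flat=F(v-\bar\cQ-\eps\bar\cM_1)$, where the divergence free field $v$ is given by Lemma \ref{meanlemma}. Since $\cQ$ and $\cM_1$ vanish to second order at $t=0$, we have $\bar Z^\flat(0)=0$ and $\partial_t\bar Z^\flat(0)=\dot v(0)$. The latter field is divergence free and supported in $\{r\le3\}$. The new iterate is again helicoidal.

We measure profiles by
$$
[U]_{i,\rho}=\sum_{j\le i}\Big(\|\partial_t^j\bar U\|_{L^\infty_t(L^2\cap L^\infty),\rho}+|z^{-1}\partial_t^j\tilde U|_\rho\Big).
$$
Since $z\le2$ and $\cO$ has bounded volume, $[UU']_{i,\rho}\lesssim[U]_{i,\rho}[U']_{i,\rho}$ for $i\le2$. Consider the norm
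$$
\eps^{-1/2}\big([\tilde Z]_{2,\rho}+[q]_{0,\rho}\big)+[\bar Z]_{2,\rho}
$$
and its unit ball centered at $(Z^0,q^0)$. Fix $\rho_0=P^{-C}$ so small that \eqref{est} and Lemma \ref{meanlemma} hold at all radii $\le\rho_0$, and that $Z^0$, $q^0$ and $tw$ have norms $[\,\cdot\,]\le P^C$ there.

The right sides of \eqref{osc} and \eqref{mean} are polynomials involving a bounded number of derivatives in $(a,\vt)$. The momentum equations are estimated with no time derivative and the constraints with two. The $L^\infty$ norm of $v$ costs two more derivatives in $a$. Suppose that the radius, which stays in $[\rho_0/2,\rho_0]$, is lowered by $\rho_0/(2I+2)$, for an integer $I$. By Lemma \ref{gev} and the structure noted after \eqref{mean}, the iteration map then sends the unit ball into the concentric ball of radius $\eps^{1/2}(PI)^C$, with Lipschitz constant $\eps^{1/2}(PI)^C$.

Take $I=\lfloor\eps^{-\beta}\rfloor$, with $\beta>0$ an absolute constant so small that $\eps^{1/2}(PI)^C\le\eps^{1/4}$. Then the first $I+1$ iterates lie in the unit ball of the radius $\rho_0/2$, and the last two are at distance at most $2\eps^{I/4}$. Let $Z$ be the iterate number $I$. Its defects in \eqref{osc} and \eqref{mean} are the left sides applied to the difference of these last two iterates. By Lemma \ref{gev}(iv), for $j\le2$ and all $t$,
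\begin{gather}
|\partial_t^jF_*|_{\eps^{3/2}}+\|\partial_t^j(F_*-{\rm Id})\|_{\eps^{3/2}}\le P^C,\label{Fstar}\\
\|\cC_{F_*}\ddot\Phi_*+(0,\mathcal B(F_*,\dot F_*))\|_{\eps^2}\le e^{-I}.\label{res}
\end{gather}

\subsubsection*{Step 4: The exact solution}
Let $u^+$ be the solution of (E) with datum
\begin{equation}\label{datum}
u^+(0)=\dot\Phi_*(0)=u(0)+\eps B^\eps+\eps\,\partial_t\bar Z(0).
\end{equation}
This datum is smooth, helicoidal, divergence free and supported in $\{r\le3\}$. It depends continuously on $b$, since $\ell,M,\rho_0,I$ can be chosen in terms of $P$ and $\eps$ only.

Put $E=F^+-F_*$, so that $E(0)=\dot E(0)=0$. Let $\|\cdot\|$ be the norm $\|\cdot\|_{\eps^2}$ truncated at any order $\ge4$. As long as $\|E\|+\|\dot E\|\le\eps^5$, we have $\|E\|_{L^\infty}\lesssim\eps$. So \eqref{dc}, written for $F^+$, implies the same estimate for $\cC_{F_*}$, with constant $P^C$. By \eqref{Fstar} and absorption, it also holds in the norm $\|\cdot\|$.

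Apply this estimate to $\ddot\Phi^+-\ddot\Phi_*$, and subtract \eqref{res} from \eqref{lag}. Lemma \ref{gev}(i) and (iii) give
$$
\|\ddot E\|\le P^C\big(\|E\|+\|\dot E\|+\eps\|\ddot E\|+e^{-I}\big).
$$
By Gronwall's lemma,
$$
\|E\|+\|\dot E\|+\|\ddot E\|\le\exp(P^C-I)\le\eps^6,
$$
uniformly in the truncation. This closes the continuity argument. Thus $\nabla u^+$ remains bounded, $u^+$ exists on $[0,T]$, and (A1) holds with $L=\eps^{-2}$. The continuous dependence on $b$ follows from Proposition \ref{local}(ii).

\subsubsection*{Step 5: The remaining properties}
Put $F^\sharp=F+(\chi f')^\eps\cZ\otimes k_0$. Then $F^+=F^\sharp+O(\eps^{1/2}P^C)$ in $C^2_tL^\infty$. This gives (ii). It also gives the bound on $\dot n^+$, because $k_*\cdot h_*=0$.

We have $\det F^\sharp=1$ and $(F^\sharp)^Tk=k_0$, so \eqref{kelvin} yields
$$
\ddot F^\sharp=-\big(H+(\chi f')^\eps q_*\,k\otimes k\big)F^\sharp .
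$$
Therefore $H^+=H+(\chi f')^\eps q_*\,k\otimes k+O(\eps^{1/3})$, and (A2) follows from \eqref{onesided}.

By \eqref{datum}, $|\nabla(u^+(0)-u(0))|\le CP\,{\bf 1}_{\cO}+\eps^{1/2}$. Lemma \ref{thin} and $\ell^{4/3}\le P^{-3}$ give (A3). Finally, $\|\eps B^\eps\|_{\eps^2}\le z(0)$ and $[\bar Z]_{2,\rho_0/2}\le1$, and (iii) follows from \eqref{datum}.
\end{proof}

\subsection{The inductive step}
An absolute exponent $C_2$ will be fixed in the next proof. We put $\tau=L^{-C_2}$ and use the notation of Lemma \ref{ode}.

\begin{definition}
A wave $(Y,z)$ on $[0,T]$ is $L$-prepared if:

{\rm(P1)} $Y(T)$ is a unit vector orthogonal to $h(T)$, and $|\dot z|\le Lz$;

{\rm(P2)} $\Gamma(T)=0$ and $\dot s(T-\tau)=0$;

{\rm(P3)} $|c|$, $|\dot\Gamma(T)|$ and $|g(T)|$ are at least $1/L$;

{\rm(P4)} with $l$ oriented by $g(T)\cdot l(T)>0$, at each time either $cN(t)\le0$ or $z(t)\le\exp(-(\log L)^4)$.
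\end{definition}

\begin{proposition}\label{step}
Let $L$ be large, $\eps=\exp(-(\log L)^2)$ and $L^+=\eps^{-2}$. Let $u$ be $(L,K)$-admissible on $[0,T]$, with $2/L\le T\le1/(4K+4)$, and suppose that it carries an $L$-prepared wave $(Y,z)$. Then there are $T^+\in(T-\tau,T)$ and an $(L^+,K+3/L)$-admissible solution $u^+$ on $[0,T^+]$, which carries an $L^+$-prepared wave $(Y^+,z^+)$ with
$$
|c^+|\ge L,\qquad z^+(0)\le\exp(-(\log L^+)^4).
$$
Moreover, Proposition \ref{add}{\rm(iii)} holds with $P=L^{C_3}$, where $C_3$ is absolute.
\end{proposition}

\begin{proof}
Put $\gamma=\dot\Gamma(T)$ and $g_0=|g(T)|$, so that $g(T)=g_0l(T)$. We shall use the polynomial
$$
p(\xi)=\xi^2(3-\xi),\qquad pp''=6\xi^2(3-\xi)(1-\xi),\qquad 0\le\xi\le1 .
$$
The function $pp''$ vanishes at $0$ and $1$ and exceeds $1.8$ on $[\frac12,\frac34]$. Its only interior critical point is $\xi_*=(3-\sqrt3)/2$, and $(pp'')'<0$ on $(\xi_*,1]$. Denote its maximum by $\nu_*^2$. For $\nu\in[\frac1{10},\nu_*]$ set
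$$
A=-\frac{36\,g_0}{c\,\gamma^2\tau^4\nu^2},\qquad\Lambda=\frac{6g_0}{\gamma\tau\nu^2}.
$$
All estimates below are uniform in $\nu$, which is chosen in Step 4.

\subsubsection*{Step 1: Insertion of the wave}
Let $Z=zm+\zeta h$ be determined by $\mu=0$ and $Z(0)=s(0)Y(0)$. Let $\kappa=F(T)^Tl(T)$ and $k_*=\kappa/|\kappa|$, so that $k=|k|l$. By \eqref{N},
$$
\cZ=A|\kappa|\,(Z-s(0)Y),\qquad q_*=-A|\kappa|N/|k|
$$
solve \eqref{kelvin}, with $|b|\le|A|L^Cz(0)$. The sign of $q_*$ is that of $cN$, and $|N|\le L^Cz$. So (P4) gives $q_*|k|^2\le1/L$. Proposition \ref{add} applies with $P=L^{C_3}$, where $C_3$ depends only on $C_2$. It yields an $(L^+,K+3/L)$-admissible solution $u^+$ on $[0,T]$, continuous in $\nu$.

Let $Y_1$ be the Jacobi field of $u$ with $Y_1(T)=l(T)$, so that $\kappa\cdot Y_1(0)=1$. With $s_0=s(T-\tau)$, define
$$
Y^+=F^+\big(Y_1(0)-A(s_0-s(0))Y(0)\big).
$$
By Proposition \ref{add}(ii), we have in $C^2([0,T])$
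$$
Y^+=Y_1+A(Z-s_0Y)+O(\eps^{1/4}),\qquad h^+=h+O(\eps^{1/4}).
$$
Put $\sigma=s-s_0$, and recall that $Z$ has $\mu=0$. Up to errors which, in $C^1$, are smaller than any fixed power of $1/L$, we obtain
\begin{equation}\label{new}
y^+m^+=y_1m_1+A\sigma\,ym,\qquad\Gamma^+=g\cdot Y_1+A\sigma\Gamma,\qquad c^+=c_1-As_0c .
\end{equation}

\subsubsection*{Step 2: The limiting equation}
Differentiate \eqref{lag} in time and use \eqref{dc} with absorption. This gives $\|\partial_t^3F\|_{H^2}\le L^C$, hence $|\ddot\Gamma|\le L^C$.

Write $t=T-\tau(1-\xi)$ with $0\le\xi\le1$, and let a prime denote $d/d\xi$. Let $\eta$ stand for any quantity bounded in $C^1_\xi$ by $L^C\tau$, with $C$ independent of $C_2$. By (P1) and (P3),
$$
y=1+\eta,\qquad s=1+\eta,\qquad m=m(T)+\eta,\qquad 1/\Lambda=\eta .
$$
Since $p''=6(1-\xi)$ and $p(0)=p'(0)=0$, (P2) and \eqref{seq} give
$$
\Gamma=-\tfrac16\gamma\tau\,(p''+\eta),\qquad\sigma=-\tfrac16c\gamma\tau^3(p+\eta).
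$$
Substituting in \eqref{new}, we find
\begin{equation}\label{asym}
\begin{gathered}
y^+m^+=\Lambda\big(p\,m(T)+\eta\big),\qquad\Gamma^+=g_0\Big(1-\frac{pp''}{\nu^2}+\eta\Big),\\
c^+=\frac{\Lambda^2\nu^2}{g_0\tau^2}(1+\eta),\qquad g^+=g_0(l(T)+\eta),\qquad n^+=n(T)+\eta .
\end{gathered}
\end{equation}
We now fix $C_2\ge2$ so large that all these errors are at most $\tau^{1/2}$. Below, $o(1)$ refers to $L\to\infty$.

Let $\xi_0=\tau^{1/20}$ and $\hat p=y^+/|\Lambda|$. On $[\xi_0,1]$ we have $p\ge\tau^{1/10}$, and therefore
\begin{equation}\label{dir}
\hat p=p+O(\tau^{1/3})\ \text{ in }C^1_\xi,\qquad m^+=\pm m(T)+o(1),\qquad|(m^+)'|\le1 .
\end{equation}
Since $V^+\ge-4(K+1)^2\ge-T^{-2}$, \eqref{ric} provides a positive increasing solution $z^+$ of $\ddot z^+=V^+z^+$. By Proposition \ref{add}(ii), $|V^+|$ is bounded by a fixed power of $L$, so $\dot z^+\le L^+z^+$. For $s^+=z^+/y^+$, equation \eqref{seq} becomes
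\begin{equation}\label{lim}
\big(\hat p^2(s^+)'\big)'=\cV s^+,\qquad\cV=\tau^2c^+\Gamma^+/\Lambda^2=\nu^2-pp''+o(1)\ \text{ in }C^1_\xi .
\end{equation}
The function $R=\hat p\,(s^+)'/s^+$ satisfies
\begin{equation}\label{R}
\hat pR'=\cV-\hat p'R-R^2,\qquad R+\hat p'=\hat p\,(z^+)'/z^+>0 .
\end{equation}

\subsubsection*{Step 3: Amplification}
We claim that, for an absolute constant $\xi_1\in(0,\frac12)$,
\begin{equation}\label{Rb}
-4\le R\le2\nu\quad\text{on }[2\xi_0,1],\qquad R\ge\nu/2\quad\text{on }[2\xi_0,\xi_1].
\end{equation}
The bound $R\ge-4$ follows from $R>-\hat p'$ and $p'\le3$. Wherever $R\ge2\nu$, we have $\hat pR'\le-R^2/2$, because $p'\ge0$ and $pp''\ge0$. Wherever $|R|\le\nu/2$ and $\xi\le\xi_1$, we have $\hat pR'\ge\nu^2/2$, provided $\xi_1$ is small. Moreover $R(\xi_0)>-\hat p'(\xi_0)=o(1)$ and $\int_{\xi_0}^{2\xi_0}d\xi/\hat p\to\infty$. These facts prove \eqref{Rb}.

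On $[2\xi_0,\xi_1]$ we thus have $(z^+)'/z^+\ge\nu/(2\hat p)\ge1/(C\xi^2)$. As $z^+$ increases on $[0,T]$, at all times up to $\xi=2\xi_0$ we get
\begin{equation}\label{amp}
\frac{z^+}{z^+_{|\xi=\xi_1}}\le\exp\big(-L^{C_2/20}/C\big)\le\exp\big(-(\log L^+)^4\big).
\end{equation}

\subsubsection*{Step 4: Choice of $\nu$}
By \eqref{Rb}, $s^+\le Cs^+(\xi_1)$ on $[\xi_1,1]$. Integrating \eqref{lim}, we find on this interval
$$
\hat p^2(s^+)'\ge s^+(\xi_1)\Big(\tfrac12\nu\,\hat p(\xi_1)-C(\nu_*^2-\nu^2)-o(1)\Big).
$$
Hence there is an absolute constant $\nu_1\in(1,\nu_*)$ such that $(s^+)'>0$ on $[\xi_1,1]$ when $\nu=\nu_1$.

For $\nu\in[\frac1{10},\nu_1]$, \eqref{lim} shows that $\cV$ has exactly one zero $\xi^+$ in $[\xi_*,1]$. It lies in the interior, satisfies $\cV'(\xi^+)\ge1/C$, and depends continuously on $\nu$. Let $T^+=T-\tau(1-\xi^+)$, so that $\Gamma^+(T^+)=0$.

Now take $\nu=\frac1{10}$. Then $\xi^+>\frac45$ and $\cV<0$ on $[\frac12,\xi^+)$. On $[\frac12,\frac34]$ we have $\cV\le-1.7$, $\hat p\le1.3$ and $\hat p'>0$. If $R$ were nonnegative on this whole interval, \eqref{R} would make it decrease there by more than $0.3$. This contradicts $R\le0.2$. So $(s^+)'$ is negative at some point of $[\frac12,\frac34]$. By \eqref{lim}, it remains negative up to $\xi^+$.

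Put $\tau^+=(L^+)^{-C_2}=o(\tau)$. The number $\dot s^+(T^+-\tau^+)$ is a continuous function of $\nu$. It is negative for $\nu=\frac1{10}$ and positive for $\nu=\nu_1$. We choose $\nu$ so that it vanishes. This gives (P2).

\subsubsection*{Step 5: The other conditions}
On $[2\xi_0,1]$, \eqref{asym} and \eqref{dir} show that $l^+$ can be oriented so that $g^+\cdot l^+=g_0(1+o(1))$. Also $|\varpi^+|\le1/\tau$. Hence
$$
|2\varpi^+y^+\dot s^+|\le8|\Lambda|\tau^{-2}s^+,\qquad
c^+s^+\,g^+\cdot l^+=\Lambda^2\nu^2\tau^{-2}s^+(1+o(1)).
$$
Since $|\Lambda|\to\infty$ and $c^+>0$, \eqref{N} gives $c^+N^+<0$ on this interval.

We finally normalize. Divide $z^+$ by $z^+(T^+)$, and replace $Y^+$ by the Jacobi field that equals $m^+(T^+)$ at time $T^+$. This divides $y^+$, $c^+$ and $\Gamma^+$ by $y^+(T^+)$, which is comparable to $|\Lambda|$. It does not affect (P2) or the sign of $N^+$. Now (P1) holds, and \eqref{amp} gives (P4) and the bound on $z^+(0)$. By \eqref{asym},
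$$
|c^+|\ge\frac1{C|\gamma|\tau^3}\ge L,\qquad|\dot\Gamma^+(T^+)|\ge\frac{|\gamma|}C,\qquad|g^+(T^+)|\ge\frac{g_0}2 .
$$
This proves (P3).
\end{proof}

\subsection{The first wave and the limit}
The field $u_s=\chi_1(r)(Jx-r^2e_3)$ is a stationary helicoidal solution without swirl, and $|u_s(a_*)|=\sqrt2$. Its flow
$$
\Phi(t,a)=e^{t\chi_1J}a-t\chi_1r^2e_3
$$
is of Gevrey class $2$. So $u_s$ is $(P,K)$-admissible on $[0,1]$ for some $K$ and all large $P$. At $a_*$ we have $h(t)=e^{tJ}e_2+e_3$ and $g(t)=\dot h(t)=-e^{tJ}e_1$.

We apply Proposition \ref{add} on $[0,1/(4K)]$ to the wave given by \eqref{ric} with $Y(0)=e_1$. We take $k_*=m_0:=(e_2-e_3)/\sqrt2$, $b=e_1+h_*$ and $P$ large. Call the resulting solution $u_0$. As $\eps\to0$, the Jacobi field of $u_0$ with $Y(0)=m_0$ satisfies $\dot Y(0)\to Jm_0+b$, while $g(0)\to-e_1$ and $\dot g(0)\to-e_2$. Hence
$$
c\to2,\qquad\Gamma(0)\to0,\qquad\dot\Gamma(0)\to-1 .
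$$
Fix $\eps$ so that all these errors are small and $\|u_0(0)-u_s\|_{L^\infty}\le\delta/8$. The solution $u_0$ is $(L_0,K_0)$-admissible for some $K_0$ and all large $L_0$.

For small $T_0$, let $Y_0$ be the Jacobi field of $u_0$ such that $Y_0(T_0)$ is the unit vector near $m_0$ that is orthogonal to $h(T_0)$ and $g(T_0)$. By continuity, $|c|$, $|\dot\Gamma(T_0)|$ and $|g(T_0)|$ exceed $\frac12$. For $0<\tau<T_0$, let $s$ solve \eqref{seq} with $\dot s(T_0-\tau)=0$ and $s(T_0)=1$, and put $z_0=ys$. As $T_0\to0$, we have $s\to1$, $y\to1$ and $\dot s\to0$, uniformly in $t$ and $\tau$. So $(Y_0,z_0)$ is a wave, and $cN<0$ on $[0,T_0]$ by \eqref{N}. Fix such a $T_0\le\min(\delta,1/(4K_0+8))$. With $\tau=L_0^{-C_2}$, this wave is $L_0$-prepared for all large $L_0$.

Put $\eps_j=\exp(-(\log L_j)^2)$ and $L_{j+1}=\eps_j^{-2}$. Take $L_0$ so large that
$$
\sum_j3/L_j\le T_0/2,\qquad\sum_j\eps_j^{1/2}\le\delta/8 .
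$$
Proposition \ref{step} can then be applied indefinitely, because $K_j\le K_0+1$ and $T_0/2\le T_j\le T_0$. It produces solutions $u_j$ on $[0,T_j]$, carrying $L_j$-prepared waves with $|c_j|\to\infty$. For $j\ge1$ and every $i$,
$$
\|u_{j+1}(0)-u_j(0)\|_{H^i}\le C(i)\Big(e^{-(\log L_j)^4+2i(\log L_j)^2}+e^{-(\log L_j)^2}L_j^{Ci}\Big),
$$
which is summable in $j$. Thus $u_j(0)$ converges in $H^\infty(\cD)$ to a divergence free helicoidal field $u^0$, supported in $\{r\le3\}$, with $\|u^0-u_s\|_{L^\infty}\le\delta/4$. Since $|h|<4$ on the support, $\|u^0\cdot h\|_{L^\infty}\le\delta$. Also $\|u^0\|_{L^\infty}\ge1$.

Suppose that the solution issued from $u^0$ has lifespan $T^*>T_0$. By Proposition \ref{local}(ii), $u_j$ and $\nabla u_j$ are then bounded on $[0,T_j]\times\cD$, uniformly in $j$. So are the values of $h$ along the trajectories of $a_*$. But at time $T_j$ we have $|Y_j|=1$ and
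$$
c_j=h\cdot(\nabla u_j)Y_j-Ju_j\cdot Y_j .
$$
Hence $c_j$ is bounded, which is a contradiction. Therefore $T^*\le T_0\le\delta$, and the last assertion of Theorem \ref{T2} follows from Proposition \ref{local}(ii). \qed

\appendix
\section{Two lemmas on divergence free fields}

The first lemma is the variational construction of the mean flow from \cite{O}, in the form that we need.

\begin{lemma}\label{meanlemma}
Let $P\ge2$ and let $u$ be $(P,K)$-admissible on $[0,T]$, with $1/P\le T\le1/(4K)$. There is a linear map $G\mapsto v$ from $C([0,T];L^2)$ to $C^2([0,T];L^2)$, preserving helicoidal symmetry, such that
$$
\PP\big(F^T(\partial_t^2+H)(Fv)-G\big)=0,\qquad\dv v=0,\qquad v(0)=0,
$$
and $\dot v(0)$ is supported in $\{r\le3\}$. For all $\rho\le P^{-C}$,
$$
\|v\|_{C^2_tL^2,\rho}\le P^C\|G\|_{C_tL^2,\rho}.
$$
\end{lemma}

\begin{proof}
On the space of divergence free $v\in H^1(0,T;L^2)$ with $v(T)=0$, consider the bilinear form
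\begin{multline*}
\mathfrak a(v,v')=\int_0^T\big(\langle\partial_t(Fv),\partial_t(Fv')\rangle-\langle HFv,Fv'\rangle\big)dt\\
+\langle(\nabla u(0)+P\cA)v(0),v'(0)\rangle .
\end{multline*}
Put $E=\int_0^T\|\partial_t(Fv)\|_{L^2}^2dt$. Then $\|Fv(t)\|_{L^2}^2\le TE$ for all $t$, so (A2) and (A3) give
$$
\mathfrak a(v,v)\ge(1-K^2T^2-KT)E\ge E/2 .
$$
Let $v_1\in L^2$ be divergence free. The Lax--Milgram lemma gives a unique $v$ such that $\mathfrak a(v,v')=-\int_0^T\langle G,v'\rangle dt-\langle v_1,v'(0)\rangle$ for all $v'$. Since $\ddot F+HF=0$ and $\dot F(0)=\nabla u(0)$, this is the weak form of
$$
\PP\big(F^TF\ddot v+2F^T\dot F\dot v-G\big)=0,\qquad\dot v(0)=P\cA v(0)+v_1,\qquad v(T)=0 .
$$
On divergence free fields, $\PP F^TF$ has an inverse of norm at most $P^C$. The equation therefore bounds $\ddot v$, first in $L^2_tL^2$ and then in $C_tL^2$:
$$
\|v\|_{C^2_tL^2}\le P^C\big(\|G\|_{C_tL^2}+\|v_1\|_{L^2}\big).
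$$

Take $v_1=0$. If $G$ is smooth in $a$, difference quotients show that $v$ is smooth too. The field $\partial^\alpha v$ solves the same problem, with commutators added to $\partial^\alpha G$ and with $v_1=P[\partial^\alpha,\cA]v(0)$. For any functions $\chi',\chi''$, the operator $\curl\chi'(1-\Delta)^{-1}\chi''\curl$ has $L^2$ norm at most $C\|\chi'\|_{W^{1,\infty}}\|\chi''\|_{W^{1,\infty}}$. So the absorption argument applies to all these commutators and gives the Gevrey bound. Symmetry follows from uniqueness.

Finally, the differential equation involves only $\dot v$. We may therefore replace $v$ by $v-v(0)$. This leaves $\dot v(0)$ unchanged, and $\dot v(0)$ lies in the range of $\cA$.
\end{proof}

\begin{lemma}\label{thin}
Let $\cO\subset\{r\le2\}$ have volume at most $C\ell^2$, and let $v\in L^2(\cD)$ be divergence free. Then
$$
\int_{\cO}|v|^2\lesssim\langle\cA v,v\rangle+\ell^{4/3}\|v\|_{L^2}^2 .
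$$
\end{lemma}

\begin{proof}
We have
$$
(1-\Delta)(\chi_1v)=\curl(\chi_1\curl v)+\chi_1v+\curl(\nabla\chi_1\times v)-\nabla(\nabla\chi_1\cdot v).
$$
Hence $\chi_1v=v'+v''$, where $v'=(1-\Delta)^{-1}\curl(\chi_1\curl v)$ satisfies $\|v'\|_{L^2}^2\le\langle\cA v,v\rangle$, and $\|v''\|_{H^1}\lesssim\|v\|_{L^2}$. We conclude by H\"older's inequality and the embedding $H^1\subset L^6$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHK} H. Abidi, T. Hmidi, S. Keraani, \emph{On the global well-posedness for the axisymmetric Euler equations}, Math. Ann. 347 (2010).
\bibitem{AS} H. Abidi, S. Sakrani, \emph{Global well-posedness of helicoidal Euler equations}, arXiv:1506.08605.
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{BCH} J. Bang, A. Cheskidov, H. Hou, \emph{Interior blow-up of smooth axisymmetric Euler flows in a cylinder}, arXiv:2612.15260.
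\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984).
\bibitem{BLL} A. C. Bronzi, M. C. Lopes Filho, H. J. Nussenzveig Lopes, \emph{Global existence of a weak solution of the incompressible Euler equations with helical symmetry and $L^p$ vorticity}, arXiv:1309.0275.
\bibitem{CHX} X. Chen, H. Hou, H. Xiang, preprint on blow-up for the unforced Boussinesq equations on $\mathbb T^2$ (2026); cited from the accounts in \cite{BCH,SWZ}.
\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\varepsilon}\cap L^2$ force}, arXiv:2309.08495.
\bibitem{Da} R. Danchin, \emph{Axisymmetric incompressible flows with bounded vorticity}, Russian Math. Surveys 62 (2007).
\bibitem{DLN} Q. Ding, J. Li, D. Niu, \emph{Biot-Savart theory and global helical Euler flows in exterior cylinders}, arXiv:2612.05060.
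\bibitem{D} A. Dutrifoy, \emph{Existence globale en temps de solutions h\'elico\"idales des \'equations d'Euler}, C. R. Acad. Sci. Paris 329 (1999).
\bibitem{ET} B. Ettinger, E. S. Titi, \emph{Global existence and uniqueness of weak solutions of three-dimensional Euler equations with helical symmetry in the absence of vorticity stretching}, SIAM J. Math. Anal. 41 (2009).
\bibitem{GZ} D. Guo, L. Zhao, \emph{Global well-posedness of weak solutions to the incompressible Euler equations with helical symmetry in $\RR^3$}, arXiv:2301.01399.
\bibitem{HK} T. Hmidi, S. Keraani, \emph{Incompressible viscous flows in borderline Besov spaces}, Arch. Ration. Mech. Anal. 189 (2008).
\bibitem{K} T. Kato, \emph{Nonstationary flows of viscous and ideal fluids in $\RR^3$}, J. Funct. Anal. 9 (1972).
\bibitem{LJ} D. Lim, I.-J. Jeong, \emph{On the optimal rate of vortex stretching for axisymmetric Euler flows without swirl}, Arch. Ration. Mech. Anal. (2025).
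\bibitem{O} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint (2026).
\bibitem{PP} H. C. Pak, Y. J. Park, \emph{Existence of solution for the Euler equations in a critical Besov space $B^1_{\infty,1}(\RR^n)$}, Comm. Partial Differential Equations 29 (2004).
\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang, \emph{Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322.
\bibitem{V} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. 145 (1998).
\bibitem{Z} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
\end{thebibliography}

\end{document}
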